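\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\IH}{\operatorname{IH}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\uCH}{\underline{\CH}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
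\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\es}{\varnothing}
\newcommand{\st}[1]{\langle #1\rangle}

\begin{document}

\noindent{\Large\bf The valuative category and monotonicity of\\ Kazhdan--Lusztig polynomials of matroids}\\

{\small
\begin{quote}
We show that a valuative functor on matroids is exact not only on the complexes that come from decompositions, but on every complex that is exact at each point of the ambient space. This identifies the valuative category with the homotopy category of Schubert matroids. We also show that the Kazhdan--Lusztig polynomial has no singly graded valuative lift. Nevertheless, we prove that the equivariant Kazhdan--Lusztig polynomial and $Z$-polynomial decrease along any weak map between two elementary quotients of the same matroid. This implies Gedeon's conjecture that uniform matroids maximize the Kazhdan--Lusztig coefficients.
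\end{quote}}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
Let $E$ be a finite set. We identify a matroid on $E$ with its base polytope in $\R^E$, and we say that there is a {\bf weak map} $M\to M'$ if $M'\subset M$. Let $\cM^+(E)$ be the category of formal direct sums of matroids on $E$, in which $\Hom(M,M')$ is $\Q$ if $M'\subset M$ and zero otherwise. Elias, Miyata, Proudfoot, and Vecchi \cite{EMPV} attach a complex in $\cM^+(E)$ to each decomposition of $M$ into matroids. It begins with $M$ and continues through the internal faces in order of decreasing dimension. These complexes generate a thick subcategory $\cI(E)$ of the bounded homotopy category, and the quotient $\cV(E)$ is the {\bf valuative category}. An additive functor on $\cM^+(E)$ is {\bf valuative} if it makes these complexes contractible. The main theorems of \cite{EMPV} say that the Orlik--Solomon algebra, along with many functors built from it by convolution, is valuative.

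Many relations among matroids do not come from a decomposition. Call a bounded complex {\bf pointwise exact} if, for each $x\in\R^E$, it becomes exact when the matroids containing $x$ are replaced by $\Q$ and the others by zero.

\begin{example}\label{ex:MV}
If $M_1$, $M_2$, $M_1\cup M_2$, and $M_1\cap M_2$ are all matroids, then the {\bf Mayer--Vietoris complex}
$$0\to M_1\cup M_2\xrightarrow{(1,1)} M_1\oplus M_2\xrightarrow{(1,-1)} M_1\cap M_2\to 0$$
is pointwise exact. For instance, let $M_1,M_2\subset U_{2,n}$ be cut out by $x_1+x_2\leq 1$ and by $x_3+x_4\leq 1$. When $n=4$, this is the decomposition of an octahedron into two pyramids. When $n\geq 5$, the two pieces overlap.
\end{example}

Our first theorem extends the exactness results of \cite{EMPV} as far as possible. Write $x(S):=\sum_{i\in S}x_i$. A {\bf Schubert matroid} is one that is cut out of a uniform matroid by inequalities $x(S_i)\leq r_i$, with $S_1\subset\cdots\subset S_m$ and $r_i\in\Z$.

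\begin{theorem}\label{thm:category}
A bounded complex lies in $\cI(E)$ if and only if it is pointwise exact, and $\cI(E)$ is generated by Mayer--Vietoris complexes. The natural functor from the bounded homotopy category of sums of Schubert matroids to $\cV(E)$ is an equivalence.
\end{theorem}

Thus valuativity can be tested on short exact sequences, and it implies exactness on all pointwise exact complexes. Theorem \ref{thm:category} categorifies the theorems of Derksen and Fink \cite{DF} that weak and strong valuations agree and that Schubert matroids form a basis for the valuative group. The closest earlier categorical result is due to Sanchez \cite{San}, who shows that Schubert matroids give full strongly exceptional collections on permutahedral and stellahedral varieties. The new point here is that decompositions alone generate all of the relations.

We next consider the Kazhdan--Lusztig polynomial $P_M(t)$ and the $Z$-polynomial $Z_M(t)$. (If $M$ has loops, then $P_M(t)=0$, and $Z_M(t)$ is computed by deleting them.) Only two-variable extensions of these polynomials are categorified in \cite{EMPV}. It is conjectured there, following Nasr, that their coefficients weakly decrease along weak maps \cite[Conjecture 8.22]{EMPV}, and it is suggested that one might explain this by making intersection cohomology into a functor. We show in Proposition \ref{prop:nogo} that no valuative functor to graded vector spaces categorifies $P_M(t)$. Our second theorem proves monotonicity for a large class of weak maps by a different method.

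A matroid $M$ is an {\bf elementary quotient} of $N$ if $N=X\setminus e$ and $M=X/e$, where $e$ is neither a loop nor a coloop of $X$. A polynomial whose coefficients are virtual representations is {\bf effective} if they are honest representations.

\begin{theorem}\label{thm:mon}
Let $M\to M'$ be a weak map between two elementary quotients of a matroid $N$, and let $\Gamma$ be a finite group acting on $E$ and preserving all three matroids. Then
$$P^\Gamma_M(t)-P^\Gamma_{M'}(t)\qquad\text{and}\qquad Z^\Gamma_M(t)-Z^\Gamma_{M'}(t)$$
are effective.
\end{theorem}

Every matroid can be reached from a uniform matroid by a canonical sequence of such weak maps, which gives the following corollary.

\begin{corollary}\label{cor:Gedeon}
For any matroid $M$ of rank $k$ on $E$ with an action of $\Gamma$, the polynomials $P^\Gamma_{U_{k,E}}(t)-P^\Gamma_M(t)$ and $Z^\Gamma_{U_{k,E}}(t)-Z^\Gamma_M(t)$ are effective.
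\end{corollary}

The statement about $P_M(t)$ is {\bf Gedeon's conjecture}, recorded in \cite[Conjecture 1.1]{LNR} and, in equivariant form, in \cite[Conjecture 1.6]{KNPV}. It was known for sparse paving matroids \cite{LNR}, for paving matroids \cite{FNV,KNPV}, and in degrees 0 and 1 \cite{KNPV}. To our knowledge it was open even for realizable matroids and trivial $\Gamma$. We do not prove monotonicity for arbitrary weak maps. As a byproduct of our argument, we show that the inverse $Z$-polynomial is unimodal (Corollary \ref{cor:Y}), as conjectured by Gao, Ruan, and Xie \cite{GRX}.

The idea behind Theorem \ref{thm:mon} is to express $P_M(t)$ in terms of the ranks of the differentials in a complex attached to the pair $(X,e)$. This complex has a monodromy operator satisfying hard Lefschetz, which forces inequalities among those ranks. An identity in the incidence algebra of $N$ then writes $P_M(t)-P_{M'}(t)$ as a sum of terms that these inequalities control. The complex is modeled on Steenbrink's weight complex \cite{Ste} and Beilinson's maximal extension \cite{Bei}; see \cite{AP} for tropical Steenbrink complexes. We analyze it using the methods that Braden, Huh, Matherne, Proudfoot, and Wang \cite{BHMPW2} developed for Rouquier complexes.

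\section{The valuative category}
In this section, we prove Theorem \ref{thm:category} and Proposition \ref{prop:nogo}. There are no morphisms between matroids of different ranks, so we fix the rank $k$. The later sections do not depend on this one.

\subsection{Pointwise exactness}
For $U\subset\R^E$, let $\Phi_U$ be the functor that takes $M$ to $\Q$ if $M$ meets $U$ and to zero otherwise, with weak maps acting by the identity when possible.

\begin{lemma}\label{lem:pointwise}
Every object of $\cI(E)$ is pointwise exact.
\end{lemma}

\begin{proof}
It suffices to treat the complex $C$ of a decomposition of $M$, at a point $x\in M$. We argue as in \cite[Proposition 5.3]{EMPV}. The intersection of the relative interior of $M$ with a small open ball around $x$ is an open cell. It is partitioned into open cells by the internal faces that contain $x$. If we remove the first term of $\Phi_{\{x\}}(C)$, we obtain the cellular complex that computes its Borel--Moore homology. This homology is spanned by the fundamental class, which is the image of the term that we removed.
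\end{proof}

\begin{lemma}\label{lem:orth}
If $\Omega$ is a Schubert matroid and $C$ is pointwise exact, then the complex $\Hom(\Omega,C)$ is exact.
\end{lemma}

\begin{proof}
Replacing each polytope by its constant sheaf turns $C$ into an exact complex of sheaves on $\R^E$. If $U$ is convex and open, then the constant sheaf on $M$ has sections $\Phi_U(M)$ over $U$ and no higher cohomology. Hence $\Phi_U(C)$ is exact.

Let $\Omega$ be defined by $x(S_i)\leq r_i$ for $i\in[m]$. For $J\subset[m]$, put $U_J:=\{x\mid x(S_i)>r_i\text{ for all }i\in J\}$. By the greedy algorithm, a single basis of $M$ maximizes all of the functionals $x(S_i)$. Thus $M$ meets $U_J$ if and only if $J\subset J(M):=\{i\mid \rk_M S_i>r_i\}$. Also, $M\subset\Omega$ if and only if $J(M)=\es$. The \v{C}ech complex of functors
$$0\to\Hom(\Omega,-)\to\Phi_{U_\es}\to\bigoplus_{|J|=1}\Phi_{U_J}\to\bigoplus_{|J|=2}\Phi_{U_J}\to\cdots$$
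is therefore exact, and the lemma follows by applying it to $C$.
\end{proof}

\subsection{Mayer--Vietoris complexes}
Call a Mayer--Vietoris complex {\bf cellular} if $M_1\cup M_2$ has a matroid decomposition in which $M_1$ and $M_2$ are unions of faces.

\begin{lemma}\label{lem:MV}
Cellular Mayer--Vietoris complexes lie in $\cI(E)$.
\end{lemma}

\begin{proof}
If one of $M_1$ and $M_2$ contains the other, the complex is contractible. Otherwise each contains a nonempty open subset of $M_1\cup M_2$, so all three have the same affine span. We work inside this span. If $M_1\cap M_2$ has empty interior, then $M_1$ and $M_2$ are the two halves of a hyperplane split, and our complex comes from that decomposition.

Suppose that $M_1\cap M_2$ has nonempty interior. Then every interior point of $M_1\cup M_2$ is interior to $M_1$ or to $M_2$. Indeed, otherwise there would be closed half-spaces containing $M_1$ and $M_2$ with that point on their boundaries. These would cover a neighborhood of the point, so they would be opposite, and $M_1\cap M_2$ would lie in a hyperplane.

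Orient the faces, with the maximal ones oriented coherently. For each of our four matroids $M$, let $C(M)$ be the complex of its internal faces. By the previous paragraph, the projections give a termwise-split exact sequence
$$0\to C(M_1\cup M_2)\to C(M_1)\oplus C(M_2)\to C(M_1\cap M_2)\to0,$$
whose total complex is contractible. The Mayer--Vietoris complex maps to this total complex by the augmentations $M\to C(M)$. The cones of the augmentations are complexes of decompositions, so this map is an isomorphism in $\cV(E)$.
\end{proof}

The next lemma uses the device, taken from \cite{DF}, of passing through unbounded polyhedra.

\begin{lemma}\label{lem:generate}
Every matroid lies in the triangulated subcategory generated by Schubert matroids and cellular Mayer--Vietoris complexes.
\end{lemma}

\begin{proof}
A {\bf base polyhedron} is a set $R=\{x\mid x(E)=k,\ x(S)\leq f(S)\text{ for all }S\}$, where $f$ is submodular with values in $\Z\cup\{\infty\}$, $f(\es)=0$, and $f(E)=k$. This class is closed under taking faces and under adding the ray spanned by a root $\epsilon_i-\epsilon_j$. Moreover, $\bar R:=R\cap[0,1]^E$ is either empty or a matroid \cite{Fuj,DF}. We prove the lemma for all nonempty $\bar R$, by induction on the number of roots outside the recession cone of $R$.

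Suppose that the recession cone contains at least one of $\pm\alpha$ for every root $\alpha$. Then the sets $S$ with $f(S)<\infty$ form a chain, because two such sets with $i\in S\setminus T$ and $j\in T\setminus S$ would exclude both of $\pm(\epsilon_i-\epsilon_j)$. Hence $\bar R$ is a Schubert matroid.

Otherwise, choose $\alpha$ with neither of $\pm\alpha$ in the recession cone, and put $R_\pm:=R\pm\R_{\geq0}\alpha$ and $R_0:=R+\R\alpha$. Then $R_+\cup R_-=R_0$ and $R_+\cap R_-=R$. A line in direction $\alpha$ that meets $R$ does so in a bounded segment. Call a face of $R$ upper (respectively lower) if it consists of upper (respectively lower) endpoints of such segments. Then $R_0$ is decomposed by the faces of $R$, the polyhedra $F+\R_{\geq0}\alpha$ for upper faces $F$, and the polyhedra $F-\R_{\geq0}\alpha$ for lower faces $F$. Intersecting with the faces of the cube shows that
$$0\to\bar R_0\to\bar R_+\oplus\bar R_-\to\bar R\to0$$
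is a cellular Mayer--Vietoris complex. The inductive hypothesis applies to $R_0$ and $R_\pm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:category}]
Let $\cS$ and $\cJ$ be the triangulated subcategories generated by Schubert matroids and by cellular Mayer--Vietoris complexes, and let $\cX$ consist of the pointwise exact complexes. We have shown that $\cJ\subset\cI(E)\subset\cX$ and that $\Hom(\cS,\cX)=0$. Because $\Hom(\cS,\cJ)=0$, the objects $C$ that fit into a distinguished triangle $S\to C\to J$ with $S\in\cS$ and $J\in\cJ$ form a triangulated subcategory. By Lemma \ref{lem:generate}, it contains every object.

If $C\in\cX$, then $S\in\cS\cap\cX$, so $\Hom(S,S)=0$ and $C\cong J$. Thus $\cJ=\cI(E)=\cX$. The functor $\cS\to\cV(E)$ is fully faithful by orthogonality, and essentially surjective by the existence of the triangles.
\end{proof}

\begin{remark}
This gives a short proof that convolutions of valuative functors are valuative \cite[Corollary 7.7]{EMPV}. Apply the functor $M\mapsto M_\psi$, which maximizes a linear functional $\psi$, to a Mayer--Vietoris complex. If $\psi$ has the same maximum on $M_1$ and $M_2$, the result is again a Mayer--Vietoris complex. If the maximum is smaller on $M_2$, then $(M_2)_\psi\subset M_1$, and the result is contractible. It remains to note that, if the union of two non-nested products is a product, then they have a factor in common.
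\end{remark}

\subsection{An obstruction for Kazhdan--Lusztig functors}
Let $c(M)$ be the coefficient of $t$ in $P_M(t)$. For a loopless matroid of rank 3, it is the number of lines minus the number of points \cite{EPW}. It vanishes on all disconnected matroids of rank 3.

\begin{proposition}\label{prop:nogo}
If $|E|=7$, there is no valuative functor $\Phi$ to vector spaces with $\dim\Phi(M)=c(M)$ for all $M$ of rank $3$.
\end{proposition}

\begin{proof}
Suppose that $\Phi$ exists. It vanishes on polytopes that are not of full dimension, so any decomposition identifies $\Phi(M)$ with the direct sum of the values of $\Phi$ on the maximal faces. Let $K(S,r)$ be the kernel of $\Phi(U_{3,7})\to\Phi(U_{3,7}\cap\{x(S)\leq r\})$. For any decomposition of $U_{3,7}$ that refines the split along $x(S)=r$, this kernel is the sum of the summands indexed by faces with $x(S)\geq r$. For a triple $T$, the space $K_T:=K(T,2)$ has dimension $c(U_{3,4})=2$.

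The triples $123$, $145$, $167$, $246$ are the circuit-hyperplanes of a sparse paving matroid, so their splits have a common matroid refinement. Hence the sum $K_{123}+K_{145}+K_{167}+K_{246}$ is direct.

On the other hand, $K_{abc}$ and $K_{abd}$ both lie in $K(ab,1)\cap K(abcd,2)$. The hyperplanes $x(ab)=1$ and $x(abcd)=2$ cut $U_{3,7}$ into four lattice path matroids, so this intersection is the summand indexed by $\{x(ab)\geq1,\ x(abcd)\geq2\}$. That matroid has five points and eight lines, so the intersection has dimension 3. Thus $K_{abc}\cap K_{abd}\neq0$.

It follows that $K_{124}\subset K_{123}\oplus K_{145}$, $K_{126}\subset K_{123}\oplus K_{167}$, and $K_{146}\subset K_{145}\oplus K_{167}$. In particular, $K_{124}\cap K_{126}\cap K_{146}=0$. The plane $K_{246}$ meets each of these three spaces nontrivially, so it is spanned by the intersections. Therefore $K_{246}\subset K_{123}+K_{145}+K_{167}$, a contradiction.
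\end{proof}

\section{Pure modules}
We now review what we need from \cite{BHMPW1,BHMPW2}. Let $X$ be a loopless matroid. We write $X^F$ and $X_F$ for the restriction to and the contraction of a flat $F$.

\subsection{Intersection cohomology}
The augmented Chow ring $\CH(X)$ is generated by classes $y_i$ for the elements $i$ and $x_F$ for the proper flats $F$. The relations are $y_i=\sum_{i\notin F}x_F$, $y_ix_F=0$ for $i\notin F$, and $x_Fx_G=0$ for incomparable flats. It satisfies Poincar\'e duality in degree $\rk X$. The $y_i$ generate the graded M\"obius algebra $\HH(X)$, which has a basis $\{y_F\}$ indexed by flats and a maximal ideal $\fm$. The Chow ring is $\uCH(X)=\CH(X)/\fm\CH(X)$, and the class $\beta=-x_\es\in\uCH(X)$ is nef. We use the following results of \cite{BHMPW1,BHMPW2}.
\begin{itemize}
\item[(a)] For a chain $\pi=\{F_1<\cdots<F_j\}$ of proper flats, put $x_\pi:=\prod x_{F_i}$. Then
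$$\CH(X)/\Ann(x_\pi)\cong\CH(X^{F_1})\otimes\uCH(X^{F_2}_{F_1})\otimes\cdots\otimes\uCH(X_{F_j}),$$
with $\HH(X)$ acting through the first factor.
\item[(b)] There is a canonical decomposition $\CH(X)=\IH(X)\oplus\bigoplus_F K_F$, where $F$ ranges over proper flats, which is orthogonal for the Poincar\'e pairing. Here $K_F=x_F\cdot(\CH(X^F)\otimes J_F)$ for a graded subspace $J_F\subset\uCH(X_F)$.
\item[(c)] Up to a shift by $\rk A$, we have $y_A\CH(X)\cong\CH(X_A)$ and $y_A\IH(X)\cong\IH(X_A)$. The class $x_F$ acts as $x_{F\setminus A}$ if $F\geq A$, and as zero otherwise.
\item[(d)] The $\HH(X)$-module $\IH(X)$ is indecomposable. The equivariant Poincar\'e polynomials of $\IH(X)$ and $\IH(X)/\fm\IH(X)$ are $Z^\Gamma_X(t)$ and $P^\Gamma_X(t)$.
\end{itemize}
Recall also that $Z_X(t)=\sum_Ft^{\rk F}P_{X_F}(t)$ is palindromic, and that $\deg P_X(t)<\frac12\rk X$ if $\rk X>0$.

\subsection{Stalks and minimal complexes}
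A graded $\HH(X)$-module is {\bf pure} if it is a finite sum of shifts of the modules $\IH(X^F)$. By (b) and induction, the modules in (a) are pure, as are their summands. The {\bf stalk} of $V$ at $A$ is $V_A:=y_AV/\fm y_AV$. If $V$ is pure and we lift each $V_B$ to a subspace of $y_BV$, then
\begin{equation}\label{eq:stalks}
y_AV=\bigoplus_{B\geq A}V_B.
\end{equation}
Indeed, the right side spans by descending induction on $A$, and the dimensions agree by (c) and (d).

The {\bf multiplicity space} $m_A(V)$ is the image in $V_A$ of the socle $\{a\in y_AV\mid\fm a=0\}$. A complex is {\bf minimal} if every $m_A$ kills its differential.

\begin{lemma}\label{lem:minimal}
A pure module $V$ is isomorphic to $\bigoplus_A\IH(X^A)\otimes m_A(V)$, graded so that $y_A\otimes a$ has the degree of $a$. A map of pure modules is invertible if it is invertible on every $m_A$. A bounded complex $C$ of pure modules is homotopy equivalent to a minimal complex with multiplicity spaces $H^j(m_A C)$. All of this holds equivariantly.
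\end{lemma}

\begin{proof}
If $A<F$, then $y_A\IH(X^F)$ is indecomposable of dimension greater than one. Thus $m_A\IH(X^F)$ is $\Q$ for $A=F$ and zero otherwise. A homogeneous endomorphism of $\IH(X^A)$ that is nonzero on $m_A$ has degree zero and is not nilpotent, so it is invertible. Hence the maps killed by every $m_A$ form the radical of the Krull--Schmidt category of pure modules, which gives the second statement. For the first, choose a graded section of the surjection $\Hom(\IH(X^A),V)\to m_A(V)$ given by $f\mapsto f(y_A)$. For the third, split each $m_AC$ into its cohomology and an exact complex, and cancel the latter by Gaussian elimination. All of these splittings may be chosen equivariantly by Maschke's theorem.
\end{proof}

\section{The complex associated with a quotient}\label{sec:complex}
In this section, we construct the complex described in the introduction and compute its minimal complex and its cohomology.

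\subsection{Linear algebra}
Let $L=\bigoplus_{j\geq0}L^j$ be finite dimensional, with operators $d:L^j\to L^{j+1}$ and $s:L^j\to L^{j-1}$ such that $d^2=s^2=0$, and $ds+sd=0$ on $L^j$ for $j\geq1$. Define a complex $\Xi(L)$ by placing a copy of $L^{a+b}$ in cohomological degree $a-b$ for each pair $a,b\geq0$. Its differential is $\partial:=d+s$, where $d$ maps position $(a,b)$ to $(a+1,b)$ and $s$ maps it to $(a,b-1)$. The {\bf monodromy} $\nu$ maps $(a,b)$ to $(a+1,b-1)$ by the identity. Both $s$ and $\nu$ are taken to be zero when $b=0$. Then $\partial^2=0$, and $\nu$ commutes with $\partial$.

\begin{lemma}\label{lem:acyclic}
If $(L,d)$ and $(L,s)$ are exact in all degrees $j\geq1$ and $\ker(d|_{L^0})\subset sdL^0$, then $\Xi(L)$ is exact.
\end{lemma}

\begin{proof}
Let $Z^b:=\ker(d|_{L^b})$, placed in position $(0,b)$. This gives a subcomplex $(Z,s)$ of $\Xi(L)$, and the quotient is exact because $d$ is exact on it. There is a short exact sequence of complexes
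$$0\to(Z^j,s)_{j\geq0}\to(L^j,s)_{j\geq0}\xrightarrow{d}(Z^{j+1},-s)_{j\geq0}\to0,$$
which shows that $H_j(Z)\cong H_{j+2}(Z)$ for $j\geq1$. These groups vanish because $L$ is bounded. The last hypothesis gives $H_0(Z)=0$.
\end{proof}

We say that $L$ is {\bf split} if $L=\cH\oplus L'$ compatibly with $d$ and $s$, where both operators vanish on $\cH$ and both are exact on $L'$. By the Krull--Schmidt theorem, this property passes to direct summands. The following lemma is a version of the K\"ahler identities argument of \cite{Sai,GN}.

\begin{lemma}\label{lem:hodge}
Suppose that each $L^j$ is graded, with a perfect symmetric pairing between degrees $i$ and $n-j-i$. Let $\omega$ be a self-adjoint operator of degree one satisfying hard Lefschetz and the Hodge--Riemann relations, with sign $(-1)^i$ in degree $i$. Suppose that $d$ preserves degrees, that $s$ is adjoint to $d$, that both commute with $\omega$, and that $ds+sd=0$ on all of $L$. Then $L$ is split.
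\end{lemma}

\begin{proof}
Complete $\omega$ to an $\mathfrak{sl}_2$-triple $(\omega,h,\Lambda)$, with $h=2i-n+j$ on the degree $i$ part of $L^j$. Put $w:=e^\omega e^{-\Lambda}e^\omega$ and $*:=w\circ(-1)^{\deg}$. If $a\in L^j$ is primitive of degree $i$ and $l=n-j-2i$, then
$$*\left(\omega^ra/r!\right)=(-1)^i\,\omega^{l-r}a/(l-r)!.$$
Thus $*^2=1$, the form $(a,*b)$ is positive definite, and the adjoint $\omega^\dagger$ for this form is $\Lambda$.

Both $d$ and $s$ are highest weight vectors of weight one in $\operatorname{End}(L)$, so
$$d^\dagger=*s*=w^{-1}sw=[\Lambda,s].$$
Taking adjoints gives $d=[s^\dagger,\omega]$. Since $s^\dagger$ is a lowest weight vector of weight $-1$, it follows that $[\Lambda,d]=-s^\dagger$. Applying $[\Lambda,-]$ to $ds+sd=0$ now yields
$$dd^\dagger+d^\dagger d=ss^\dagger+s^\dagger s.$$
Let $\cH$ and $L'$ be the kernel and the image of this operator.
\end{proof}

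\subsection{The construction}
Let $N$ be a loopless matroid of rank $n$ on $E$, and let $M=X/e$ be an elementary quotient of $N=X\setminus e$. Let $\cU$ be the set of flats $F$ of $N$ with $\rk_MF<\rk_NF$, or equivalently those that span $e$ in $X$. Let $\cD$ be the set of remaining flats of $N$. These are precisely the flats of $X$ that do not contain $e$. We have $\es\in\cD$ and $E\in\cU$. Everything below is equivariant for any finite group preserving $N$ and $M$.

In the notation of (b), put
$$V:=\IH(X)\oplus\bigoplus_{F\in\cD}K_F\subset\CH(X).$$
If $e\in G$ and $F\in\cD$, then $F$ does not contain $G$. Thus $x_F$ acts on $K_G$ either by zero or through the factor $\CH(X^G)$. The sum of these $K_G$ is therefore stable under $\HH(X)$ and under $x_F$ for $F\in\cD$, and so is its orthogonal complement $V$.

For a chain $\pi$ in $\cD$, which may contain the flat $\es$, let $V^\pi:=V/\{a\in V\mid x_\pi a=0\}$. Define
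$$C^j:=\bigoplus_{|\pi|=j}V^\pi.$$
Let $d$ be the alternating sum of the projections $V^\pi\to V^{\pi\cup\{F\}}$, and let $s$ be the corresponding alternating sum of the maps $x_F:V^{\pi\cup\{F\}}\to V^\pi$. They are adjoint for the perfect pairings $\deg(x_\pi ab)$. As in a Koszul complex, we have $d^2=s^2=0$ and
$$ds+sd=\sum_{F\in\cD}x_F=y_e.$$
Since $y_e$ kills $C^j$ for $j\geq1$, we may form $\Xi:=\Xi(C)$. We raise degrees by $b$ in position $(a,b)$, which makes $\Xi$ a complex of pure modules. Apart from one copy of $\IH(X)$ in degree zero, every indecomposable summand of a term of $C$ or $\Xi$ is a shift of $\IH(X^A)$ with $A\in\cD$.

Let $\tilde C$ be defined in the same way with $\CH(X)$ in place of $V$, so that $C$ is an orthogonal summand of $\tilde C$. By (c), for $A\in\cD$, the object $y_A\tilde C$ is a shift of the analogous object for the pair $(X_A,e)$.

\begin{lemma}\label{lem:exact}
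For $A\in\cD$, the stalk complex $(C_A,d)$ is exact, the cohomology of $(y_AC,d)$ is $y_ey_AV$ in degree zero, and $y_A\Xi$ is exact.
\end{lemma}

\begin{proof}
For the first statement, we may replace $C$ by $\tilde C$ and assume that $A=\es$. If $\es\notin\pi$, then (a) shows that $\CH(X)^\pi\to\CH(X)^{\pi\cup\{\es\}}$ is an isomorphism on stalks at $\es$. Thus $\tilde C_\es$ is the cone of an isomorphism.

By \eqref{eq:stalks}, the quotient of $y_AC$ by $y_ey_AV$ is filtered by the complexes $C_B$ with $A\leq B\in\cD$. This proves the second statement. By duality, $(y_AC,s)$ is also exact in positive degrees. Since $sd=y_e$ on $C^0$, Lemma \ref{lem:acyclic} gives the third statement.
\end{proof}

\subsection{Hard Lefschetz for the monodromy}
We define the {\bf weight} of an element of degree $i$ in $y_AC^m$ or $y_A\Xi^m$ to be $n-m+\rk A-2i$. We use the same convention for subquotients and for homotopy equivalent complexes. The differentials lower weights by one, $\nu$ preserves them, and the pairing $(y_Aa,y_Ab)\mapsto\deg(y_Ax_\pi ab)$ matches opposite weights. This pairing descends to a perfect pairing on $m_A(C)$, because the socle of $y_AC$ is the orthogonal complement of $\fm y_AC$.

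\begin{lemma}\label{lem:split}
For $A\in\cD$, $m_A(C)$ is split, and $\cH_A^j:=H^j(m_A(C),d)$ has weight zero.
\end{lemma}

\begin{proof}
For the first statement, we again reduce to $\tilde C$ and $A=\es$, and we verify the hypotheses of Lemma \ref{lem:hodge}. The operator $ds+sd=y_e$ vanishes on $m_\es(\tilde C)$. Choose an invariant class $\omega\in\CH^1(X)$ whose image in $\uCH(X)$ is ample. For a chain $\pi$, the ring $R:=\CH(X)^{\pi\cup\{\es\}}$ is a tensor product of Chow rings of matroids. It satisfies hard Lefschetz and the Hodge--Riemann relations for $\omega+\lambda\beta$ for all $\lambda\geq0$ \cite{AHK}.

If $\es\in\pi$, then $m_\es(\CH(X)^\pi)=R$. If $\es\notin\pi$, then $\Ann(x_\es)=\fm\CH(X)^\pi$, so the socle of $\CH(X)^\pi$ is generated by $x_\es$. Hence $m_\es(\CH(X)^\pi)=x_\es R$, with the pairing $(x_\es a,x_\es b)=-\deg_R(\beta ab)$. The descent lemma \cite[Lemma 1.16]{CKS}, in the form \cite[Theorem 3.2]{Cat}, says that $R/\Ann(\beta)$ with the pairing $\deg_R(\beta ab)$ satisfies hard Lefschetz and the Hodge--Riemann relations for $\omega$. The minus sign compensates for the shift in degree, so Lemma \ref{lem:hodge} applies.

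We prove the second statement by descending induction on $A$. Consider the stalk at $A$ of the minimal complex of $(C,d)$. Its $j^{\text{th}}$ term is the sum of $\cH_A^j$ and the stalks of summands supported on larger flats. The latter have positive weights, by the inductive hypothesis and the degree bound on Kazhdan--Lusztig polynomials. By minimality, the differential therefore vanishes in weights $\leq0$. The stalk complex is exact by Lemma \ref{lem:exact}, so $\cH^j_A$ has no negative weights. Finally, $\cH_A^j$ is dual to $H_j(m_A(C),s)$, which is isomorphic to $\cH_A^j$ by the first statement. Thus it has no positive weights either.
\end{proof}

\begin{proposition}\label{prop:HL}
The minimal complex $T$ of $\Xi$ has terms
$$T^m=\bigoplus_{A\in\cD}\;\bigoplus_{\substack{j\geq|m|\\ j\equiv m\ (2)}}\IH(X^A)\otimes\cH^j_A,$$
together with one copy of $\IH(X)$ when $m=0$. If $m'=m+2c$ with $c\geq0$ and $m+m'\geq0$, then $\nu^c:T^m\to T^{m'}$ is a split surjection.
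\end{proposition}

\begin{proof}
By Lemmas \ref{lem:acyclic} and \ref{lem:split}, the cohomology of $m_A(\Xi)$ is $\Xi(\cH_A)$. This has one copy of $\cH_A^j$ in each of the degrees $-j,-j+2,\ldots,j$, and $\nu$ takes each copy isomorphically to the next. We transport $\nu$ to a chain map on $T$ using the homotopy equivalence. Lemma \ref{lem:minimal} gives the description of $T^m$, and shows that $\nu^{m'}:T^{-m'}\to T^{m'}$ is invertible. This map factors through $\nu^c:T^m\to T^{m'}$.
\end{proof}

\subsection{Stalks along the deletion}
To compare different quotients of $N$, we need stalks indexed by the flats of $N$. From now on, all flats are flats of $N$ unless we say otherwise, and $y_A$ is the class of the closure of $A$ in $X$. For a pure $\HH(X)$-module $Y$, put
$$Y\st A:=y_AY\Big/\sum_{B>A}y_BY.$$
By \eqref{eq:stalks}, this is the sum of the stalks of $Y$ at those of $A$ and $A\cup\{e\}$ that are flats of $X$. After choosing lifts, we again have
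\begin{equation}\label{eq:Nstalks}
y_AY=\bigoplus_{B\geq A}Y\st B.
\end{equation}

Let $A<G$ with $A\in\cD$ and $G\in\cU$, and put $r:=\rk G-\rk A$. The poset $[A,G]\cap\cD$ consists of the elements of a geometric lattice of rank $r$ that are not above a given atom. It is therefore a geometric semilattice of rank $r-1$. By \cite{WW}, the order complex of $(A,G)\cap\cD$ is shellable of dimension $r-2$. Let $h[A,G]$ be its reduced homology, which is concentrated in that degree.

\begin{proposition}\label{prop:cohomology}
For $A\in\cD$, there is an isomorphism of graded representations
$$H^{-r}(\Xi\st A)\cong\bigoplus_{\substack{A<G\in\cU\\ \rk G-\rk A=r}}h[A,G]\otimes\IH(X)\st G.$$
\end{proposition}

\begin{proof}
For a pure module $Y$, consider the complex that has $\bigoplus y_{B_j}Y$ in degree $-j$, where the sum is over chains $A=B_0<\cdots<B_j$. The differential is the alternating sum of the inclusions obtained by omitting some $B_i$ with $i\geq1$. By \eqref{eq:Nstalks}, this complex is the sum over $G\geq A$ of $Y\st G$ tensored with the augmented chain complex of $(A,G]$. It is therefore a resolution of $Y\st A$, and it is natural in $Y$.

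Apply this resolution to $\Xi$. The chains contained in $\cD$ span a subcomplex, which is exact by Lemma \ref{lem:exact}. If $B_j\in\cU$, then $y_e$ divides $y_{B_j}$, so $y_{B_j}\Xi=y_{B_j}\IH(X)$, in degree zero. The quotient is thus the sum over $A<G\in\cU$ of $\IH(X)\st G$ tensored with the chain complex of $(A,G]$ relative to $(A,G)\cap\cD$, with simplices of dimension $j-1$ in degree $-j$. Since $(A,G]$ is contractible, this relative complex has cohomology $h[A,G]$ in degree $\rk A-\rk G$.
\end{proof}

\section{Monotonicity}
We now take characters and prove Theorem \ref{thm:mon}.

\subsection{The incidence algebra}
We work in the equivariant incidence algebra \cite{Pro} of the lattice of flats of $N$. An element $f$ assigns to each pair $A\leq F$ a Laurent polynomial $f[A,F]$ in $v$ and $q$, with coefficients in the representation ring of the stabilizer of the pair, compatibly with conjugation. The product is
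$$(fg)[A,F]=\sum_{A\leq B\leq F}f[A,B]\otimes g[B,F],$$
where each orbit of terms is understood as an induced representation. Let $1_\cU$ be the diagonal idempotent supported on $\cU$. For $r=\rk F-\rk A$, put
$$p[A,F]:=v^rP_{N_A^F}(v^{-2}),\qquad z[A,F]:=v^rZ_{N_A^F}(v^{-2}),\qquad\zeta[A,F]:=v^{-r},$$
using the equivariant polynomials. Then $z=\zeta p$, the element $z$ is invariant under $v\mapsto v^{-1}$, and $p$ is a polynomial in $v$ whose constant term is the identity. We write $\ch$ for the character of a representation, with $v$ recording the weight, and we put $\chi_j:=q^{-j}+q^{-j+2}+\cdots+q^j$.

Consider the column vectors $\tilde p[A]:=\ch\IH(X)\st A$ and $\tilde z[A]:=\ch y_A\IH(X)$. By \eqref{eq:Nstalks} we have $\tilde z=\zeta\tilde p$, so we may define
$$\tau:=p^{-1}\tilde p=z^{-1}\tilde z.$$
If $A\in\cU$, then $\tilde p[A]=p[A,E]$. If $A\in\cD$, then the stalk of $\IH(X)$ at $A$ contributes positive weights to $\tilde p[A]$, and the stalk at $A\cup\{e\}$ contributes nonnegative weights. Thus $\tau$ is a polynomial in $v$. It is also invariant under $v\mapsto v^{-1}$, so it is equal to the constant term of $\tilde p$. In particular, $\tau$ is effective and $\tau[E]=1$. (This is the deletion formula of \cite{BV}.)

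With the convention that $\cH_A=0$ for $A\in\cU$, define
\begin{align*}
W[A,E]&:=\tau[A]+\sum_j\cH^j_A\,\chi_j,\\
\sigma[A,E]&:=\sum_mq^m\ch\big(T^m\st A/\ker\partial\big),\\
\rho[A,E]&:=\sum_mq^m\ch\big(y_AT^m/\ker\partial\big).
\end{align*}
For $F\in\cU$, we define the entries at $[A,F]$ by applying the same construction to the restriction of $X$ to $F\cup\{e\}$. For $F\in\cD$, we set them equal to zero. Finally, put $\Theta[A,G]:=h[A,G]\,q^{\rk A-\rk G}$ if $A\in\cD$ and $G\in\cU$, put $\Theta[G,G]:=1$ if $G\in\cU$, and let the other entries of $\Theta$ vanish. Note that $W$ and $\Theta$ do not involve $v$.

We write $f_m$ for the coefficient of $q^m$ in $f$.

\begin{proposition}\label{prop:numerics}
These elements have the following properties.
\begin{itemize}
\item[{\em (i)}] $pW=(1+q/v)\,\sigma+\Theta p$ and $zW=(1+q/v)\,\rho+1_\cU z$.
\item[{\em (ii)}] If $m\leq m'$ have the same parity and $m+m'\geq0$, then $\sigma_m-\sigma_{m'}$ and $\rho_m-\rho_{m'}$ are effective.
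\item[{\em (iii)}] $(\sigma_{-1}-\sigma_1)[\es,E]=v^{n-1}P^\Gamma_M(v^{-2})$ and $(\rho_{-1}-\rho_1)[\es,E]=v^{n-1}Z^\Gamma_M(v^{-2})$.
\end{itemize}
\end{proposition}

\begin{proof}
In the columns indexed by $\cD$, every term of (i) and (ii) vanishes. It therefore suffices to treat the column indexed by $E$. By Proposition \ref{prop:HL} and Lemma \ref{lem:split},
$$\sum_mq^m\ch T^m\st A=(pW)[A,E]\qquad\text{and}\qquad\sum_mq^m\ch y_AT^m=(zW)[A,E].$$
The corresponding series for the cohomology are $(\Theta p)[A,E]$ and $(1_\cU z)[A,E]$. For $A\in\cD$, this follows from Proposition \ref{prop:cohomology} and Lemma \ref{lem:exact}. For $A\in\cU$, it holds because $y_AT=y_A\IH(X)$. Since $\partial$ raises $m$ by one and lowers the weight by one, we obtain (i).

By Proposition \ref{prop:HL}, a power of $\nu$ maps $T^m\st A$ onto $T^{m'}\st A$ and $y_AT^m$ onto $y_AT^{m'}$. It preserves weights and commutes with $\partial$, which gives (ii).

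For (iii), we take all entries at $[\es,E]$. Apply $\st\es$ to the minimal complex of $(C,d)$, and let $k_j$ be the character of the $j^{\text{th}}$ term. The complex $T\st\es$ has no cohomology in degrees $m\geq0$, so for such $m$ we have
$$k_m+k_{m+2}+\cdots=\ch T^m\st\es=\sigma_m+v^{-1}\sigma_{m-1}.$$
Hence $k_m=(\sigma_m-\sigma_{m+2})+v^{-1}(\sigma_{m-1}-\sigma_{m+1})$, and the sum $\sum_{m\geq0}(-v)^mk_m$ telescopes to $v^{-1}(\sigma_{-1}-\sigma_1)$.

This sum is also the Euler characteristic of $C\st\es$, with degree $i$ recorded by $v^{n-2i}$. The stalk $C_\es$ contributes zero by Lemma \ref{lem:exact}. If $M$ is loopless, then $\{e\}$ is a flat of $X$, and the stalk there contributes $v^{n-2}P^\Gamma_M(v^{-2})$. Otherwise there is no further contribution, and $P^\Gamma_M(t)=0$. This proves the first formula. The second is proved in the same way, using that the cohomology of $(C,d)$ is $y_e\IH(X)$, which has Poincar\'e polynomial $tZ^\Gamma_M(t)$.
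\end{proof}

Setting $q=-v$ in Proposition \ref{prop:numerics}(i), we find that
\begin{equation}\label{eq:idempotent}
W|_{q=-v}=z^{-1}1_\cU z\qquad\text{and}\qquad\Theta|_{q=-v}=\zeta^{-1}1_\cU\zeta.
\end{equation}
These equations determine $W$ and $\Theta$, which depend only on $q$.

\subsection{Comparing two quotients}
\begin{proof}[Proof of Theorem \ref{thm:mon}]
If $N$ has loops, then both Kazhdan--Lusztig polynomials vanish, and deleting the loops does not affect the $Z$-polynomials. We may therefore assume that $N$ is loopless. We use primes for the objects attached to $M'$.

The weak map gives $\rk_{M'}\leq\rk_M$, so $\cU\subset\cU'$ and $1_{\cU'}1_\cU=1_\cU$. By \eqref{eq:idempotent}, we have $W'W=W$ and $\Theta'\Theta=\Theta$. Therefore
$$pW-\Theta p=(pW'-\Theta'p)\,W+\Theta'\,(pW-\Theta p),$$
and there is a similar identity for $zW-1_\cU z$. Dividing by $1+q/v$, which is not a zero divisor, we obtain
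\begin{equation}\label{eq:leibniz}
\sigma=\sigma'W+\Theta'\sigma\qquad\text{and}\qquad\rho=\rho'W+1_{\cU'}\rho.
\end{equation}

Let $\lambda(f):=f_{-1}-f_1$. For $j,r\geq0$, we have
\begin{equation}\label{eq:lambda}
\lambda(\chi_jf)=f_{-j-1}-f_{j+1}\qquad\text{and}\qquad\lambda(q^{-r}f)=f_{r-1}-f_{r+1}.
\end{equation}
By Proposition \ref{prop:numerics}(ii), both expressions are effective when $f$ is an entry of $\sigma$, $\sigma'$, $\rho$, or $\rho'$.

Now evaluate \eqref{eq:leibniz} at $[\es,E]$. Since $W[E,E]=1$ and $\es\notin\cU'$, we get
\begin{align*}
(\sigma-\sigma')[\es,E]&=\sum_{F\neq E}\sigma'[\es,F]\otimes W[F,E]+\sum_{G\in\cU'}q^{-\rk G}\,h'[\es,G]\otimes\sigma[G,E],\\
(\rho-\rho')[\es,E]&=\sum_{F\neq E}\rho'[\es,F]\otimes W[F,E].
\end{align*}
Each $W[F,E]$ is an effective combination of the polynomials $\chi_j$. By \eqref{eq:lambda}, $\lambda$ takes both right sides to effective polynomials. The theorem now follows from Proposition \ref{prop:numerics}(iii).
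\end{proof}

\begin{example}
Let $N$ be the Boolean matroid on $\{1,2,3,4\}$, let $M=U_{3,4}$, and let $M'$ be the matroid whose only circuit is $F=\{1,2,3\}$. Then $\cU=\{E\}$, $\cU'=\{F,E\}$, and $W[F,E]=\chi_1$. We have $\sigma[F,E]=v$ and
$$\sigma'[\es,F]=\frac{(v+q+q^{-1})^3-q^{-3}}{1+q/v}=3vq^{-2}+3v^2q^{-1}+(v^3+3v)+2v^2q+vq^2.$$
The only nonzero contribution is $(\sigma'_{-2}-\sigma'_2)[\es,F]=2v$. This agrees with $P_M(t)-P_{M'}(t)=2t$.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:Gedeon}]
We may assume that $k<|E|$. Let $N$ be the Higgs lift of $M$, whose rank function is $\min(|S|,\rk_MS+1)$. Let $M^+$ be the truncation of $N$, whose rank function is $\min(|S|,\rk_MS+1,k)$. Both $M$ and $M^+$ are elementary quotients of $N$ \cite[Section 7.3]{Oxl}, there is a weak map $M^+\to M$, and $\Gamma$ preserves all three matroids. Thus Theorem \ref{thm:mon} applies. After $k$ iterations of $M\mapsto M^+$, we reach $U_{k,E}$.
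\end{proof}

\subsection{The inverse \boldmath{$Z$}-polynomial}
We conclude with one more consequence of the construction. For a loopless matroid $N$ of rank $n$, the {\bf inverse \boldmath{$Z$}-polynomial} is characterized by $z^{-1}[\es,E]=(-v)^nY^\Gamma_N(v^{-2})$. Its unimodality was proved for sparse paving matroids, and conjectured in general, in \cite{GRX}.

\begin{corollary}\label{cor:Y}
For $i\leq n/2$, the coefficient of $t^{i-1}$ in $Y^\Gamma_N(t)$ is isomorphic to a subrepresentation of the coefficient of $t^i$. In particular, the palindromic polynomial $Y_N(t)$ is unimodal.
\end{corollary}

\begin{proof}
We may assume that $n>0$. Let $M$ be the truncation of $N$, so that $\cU=\{E\}$. Equation \eqref{eq:idempotent} says that $q^nY^\Gamma_N(q^{-2})=W[\es,E]$, which is an effective combination of the polynomials $\chi_j$.
\end{proof}

{\small
\begin{thebibliography}{BHM$^+$26}
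\bibitem[AHK18]{AHK} K. Adiprasito, J. Huh, and E. Katz, \emph{Hodge theory for combinatorial geometries}, Ann. of Math. 188 (2018).
\bibitem[AP20]{AP} O. Amini and M. Piquerez, \emph{Hodge theory for tropical varieties}, arXiv:2007.07826.
\bibitem[Bei87]{Bei} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289, Springer, 1987.
\bibitem[BHM$^+$22]{BHMPW1} T. Braden, J. Huh, J. Matherne, N. Proudfoot, and B. Wang, \emph{A semi-small decomposition of the Chow ring of a matroid}, Adv. Math. 409 (2022).
\bibitem[BHM$^+$26]{BHMPW2} T. Braden, J. Huh, J. Matherne, N. Proudfoot, and B. Wang, \emph{Singular Hodge theory for combinatorial geometries}, J. Amer. Math. Soc. (2026), arXiv:2010.06088.
\bibitem[BV20]{BV} T. Braden and A. Vysogorets, \emph{Kazhdan--Lusztig polynomials of matroids under deletion}, Electron. J. Combin. 27 (2020).
\bibitem[Cat08]{Cat} E. Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008), arXiv:0707.1352.
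\bibitem[CKS87]{CKS} E. Cattani, A. Kaplan, and W. Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. 87 (1987).
\bibitem[DF10]{DF} H. Derksen and A. Fink, \emph{Valuative invariants for polymatroids}, Adv. Math. 225 (2010).
\bibitem[EMPV24]{EMPV} B. Elias, D. Miyata, N. Proudfoot, and L. Vecchi, \emph{Categorical valuative invariants of polyhedra and matroids}, arXiv:2401.06869.
\bibitem[EPW16]{EPW} B. Elias, N. Proudfoot, and M. Wakefield, \emph{The Kazhdan--Lusztig polynomial of a matroid}, Adv. Math. 299 (2016).
\bibitem[FNV23]{FNV} L. Ferroni, G. Nasr, and L. Vecchi, \emph{Stressed hyperplanes and Kazhdan--Lusztig $\gamma$-positivity for matroids}, arXiv:2110.08869.
\bibitem[Fuj05]{Fuj} S. Fujishige, \emph{Submodular functions and optimization}, 2nd ed., Elsevier, 2005.
\bibitem[GN90]{GN} F. Guill\'en and V. Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990).
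\bibitem[GRX25]{GRX} A. Gao, X. Ruan, and M. Xie, \emph{The inverse $Z$-polynomial of a matroid}, arXiv:2507.01332.
\bibitem[KNPV23]{KNPV} T. Karn, G. Nasr, N. Proudfoot, and L. Vecchi, \emph{Equivariant Kazhdan--Lusztig theory of paving matroids}, arXiv:2202.06938.
\bibitem[LNR21]{LNR} K. Lee, G. Nasr, and J. Radcliffe, \emph{A combinatorial formula for Kazhdan--Lusztig polynomials of sparse paving matroids}, Electron. J. Combin. 28 (2021).
\bibitem[Oxl11]{Oxl} J. Oxley, \emph{Matroid theory}, 2nd ed., Oxford University Press, 2011.
\bibitem[Pro21]{Pro} N. Proudfoot, \emph{Equivariant incidence algebras and equivariant Kazhdan--Lusztig--Stanley theory}, Algebr. Comb. 4 (2021).
\bibitem[Sai88]{Sai} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).
\bibitem[San23]{San} M. Sanchez, \emph{Derived categories of permutahedral and stellahedral varieties}, arXiv:2311.04203.
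\bibitem[Ste76]{Ste} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).
\bibitem[WW86]{WW} M. Wachs and J. Walker, \emph{On geometric semilattices}, Order 2 (1986).
\end{thebibliography}}

\end{document}
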